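\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{Notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{Example}[thm]{Example}
\newtheorem{Conclusion}[thm]{Conclusion}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\p}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Dc}{\mathcal{D}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ext}{Ext}

\title{Normal singularities and their deformations, read on the discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(S,0)$ be any normal complex surface singularity and let $\Delta$ be the discriminant of a generic projection of $(S,0)$ onto $\C^2$. We show that the semi-universal base of $(S,0)$ is, up to a smooth factor, a closed subspace of the semi-universal base of the plane curve $\Delta$, and we determine its points. They are the deformations of $\Delta$ over which the monodromy of the projection extends and along which a local Chern number is constant. For rational singularities the second condition is automatic, so the criterion is purely topological. This answers, for all normal surfaces, a question asked by R.~Bondil for minimal singularities. The smoothing components correspond to strata of curves with nodes and cusps, and in multiplicity at least five a single such stratum determines the surface. This last fact comes from a theorem in higher dimension: apart from exceptions involving multiplicity four, a normal isolated singularity of dimension at least three is determined by its generic discriminant.
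\end{abstract}

\maketitle

\section*{Introduction}

Since Zariski, a basic way of studying a germ of complex space of dimension $n$ has been to project it onto $\C^n$ and to look at the discriminant. For a generic projection, this hypersurface is the image of the first local polar variety of L\^e D.T. and B.~Teissier \cite{LT}. For a normal surface $(S,0)$ it is a plane curve $\Delta$, whose equisingularity class was computed by R.~Bondil \cite{Bo} when $(S,0)$ is a minimal singularity.

Bondil observed that $\Delta$ forgets part of the surface. He ended his paper by asking whether it nevertheless governs the {\em deformations} of the surface \cite[rem.~11.6]{Bo}. Which deformations of $\Delta$ come from deformations of $(S,0)$? Can the Scott deformation of a minimal singularity be obtained from that of its discriminant?

The model for these questions is the work of T.~de Jong and D.~van Straten \cite{JS2,JS3}, who describe the deformations of a sandwiched singularity through those of a decorated plane curve. Their curve depends on the choice of a birational map to $\C^2$, and even a rational singularity need not have such a map. For arbitrary surfaces they use instead a projection to a hypersurface in $\C^3$, which has non-isolated singularities \cite{JS1}.

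We answer Bondil's questions for {\em every} normal surface singularity, in terms of the following data.

\begin{defi}
The {\em discriminant data} of a generic projection $p:(S,0)\to(\C^2,0)$ of degree $m$ are:

(i) the curve $\Delta$;

(ii) the monodromy $\rho$ of $p$ over the complement of $\Delta$, with values in the symmetric group $\mathfrak S_m$;

(iii) a number $\gamma$, the local second Chern number of $p_*\Oc_S$ (def.~\ref{def-gamma}).
\end{defi}

Let $(\Delta_t)_{t\in T}$ be the semi-universal deformation of $\Delta$, and let $\Sigma\subset T$ be the set of those $t$ for which $\rho$ extends to the complement of $\Delta_t$. Each $t\in\Sigma$ defines a normal surface covering the plane, and hence a number $\gamma(t)$. Let $B_S$ be the semi-universal base of $(S,0)$. Our main result (thm.~\ref{main}) gives a closed embedding of complex germs
$$B_S\times\C^k\hookrightarrow T,\qquad\text{with underlying set}\quad\{t\in\Sigma:\ \gamma(t)=\gamma(0)\}.$$
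If $(S,0)$ is rational, this set is the whole of $\Sigma$. The smoothing components correspond to strata of curves with $\nu$ nodes and $\kappa$ cusps, on which the numerical condition reads $3\nu+4\kappa=12\gamma(0)$ (thm.~\ref{thm-smoothing}).

Our second result says that the information lost by $\Delta$ is recovered in one more dimension. Let two normal germs of dimension at least three, smooth in codimension two, have isomorphic generic discriminants. Then they are isomorphic, unless their multiplicities are $3$ and $4$, or both $4$ (thm.~\ref{thm-torelli} and cor.~\ref{cor-torelli}). The same holds for topological types. Applied to the total space of a smoothing, this shows that a surface of multiplicity at least five is determined by any one of the strata above.

Several ideas used here have a history. The comparison between the deformations of a {\em smooth projective} surface and those of its branch curve is due to J.~Wahl \cite{Wa1}. Germs of finite maps of smooth surfaces are studied through their branch curves in \cite{Ku3}. The nodes and cusps of a perturbed projection of a complete intersection surface are counted in \cite{NOT}. For the role of non-normal special fibres in families of surfaces see \cite{Ko,St}. Our number $\gamma$ detects them, much as the $\delta$-invariant detects the failure of simultaneous normalisation for curves \cite{Te}. The bound which settles the rational case adapts an argument of R.~Elkik \cite{El}.

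For cones, the second result is the statement proposed by O.~Chisini \cite{Ch} for generic coverings of $\p^2$. It was proved by Vik.~S.~Kulikov and S.~Nemirovski in degree at least twelve \cite{Ku1,Ne}, and by Kulikov for linear projections \cite{Ku2}; see \cite{Ku4} for coverings of $\p^n$. Following Kulikov we work on the fibre product of the two coverings. His intersection numbers are not available on a non-homogeneous germ, which is the case we need. We use instead a local form of the connectedness theorems of \cite{FL}.

\medskip
\noindent{\bf Organisation of the paper:}

\smallskip
Section~\ref{sec-simple} fixes the class of projections that we use, and section~\ref{sec-braid} introduces the set $\Sigma$. The number $\gamma$ is defined in section~\ref{sec-gamma}. In section~\ref{sec-defect} we show that it measures the failure of flatness.

The main results come next:

\noindent$\bullet$ section~\ref{sec-main} describes the semi-universal deformation;

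\noindent$\bullet$ section~\ref{sec-smoothing} identifies its smoothing components;

\noindent$\bullet$ section~\ref{sec-torelli} treats the discriminant in dimension at least three;

\noindent$\bullet$ section~\ref{sec-scott} returns to the Scott deformation.

\section{Simple projections and their discriminants}
\label{sec-simple}

Let $(S,0)$ be a normal surface germ and let $p:(S,0)\to(\C^2,0)$ be finite of degree $m\geq2$. Since $S$ is Cohen--Macaulay, $E:=p_*\Oc_S$ is free of rank $m$. The {\em discriminant} $\Delta$ is the curve defined by the determinant $F$ of the trace form of $E$. The same definition applies to any finite locally free algebra, and it commutes with base change.

\begin{defi}
The projection $p$ is {\em simple} if $\Delta$ is reduced.
\end{defi}

A generic linear projection is simple, and its degree is the multiplicity of $(S,0)$ (cf.~\cite[thm.~1.3 and \S8.3]{Bo}). Until section~\ref{sec-scott}, simplicity is all we require of $p$.

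Consider any finite flat covering of a smooth surface whose discriminant is reduced. On a disc transverse to the discriminant at a smooth point, the determinant of the trace form has a simple zero. So near such a point the covering consists of one {\em fold} $w^2=F$ and of unramified sheets. In particular the covering surface is Cohen--Macaulay with isolated singularities, hence normal.

\begin{defi}
A {\em deformation of $p$} over a germ $(Z,0)$ is a deformation of $(S,0)$ over $Z$, together with a $Z$-morphism to $\C^2\times Z$ extending $p$. Equivalently, it is a finite free $\Oc_{\C^2\times Z}$-algebra whose closed fibre is identified with $E$. Two deformations are {\em equivalent} if they become isomorphic after a $Z$-automorphism of $\C^2\times Z$ which is the identity on the closed fibre.

The discriminant of a deformation of $p$ is a deformation of $\Delta$ inside $\C^2\times Z$. A deformation of $\Delta$ which arises in this way is said to {\em lift}.
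\end{defi}

\begin{lem}
\label{lem-unique}
Let $p$ be simple and $Z$ Artinian. If two deformations of $p$ over $Z$ have the same discriminant in $\C^2\times Z$, there is a unique isomorphism between the two algebras which induces the identity of $E$.
\end{lem}

\begin{proof}
Outside $\Delta$ both algebras are \'etale, and the statement is clear there. Near a smooth point of $\Delta$, lift the idempotents of $E$. Each algebra becomes a product of copies of $\Oc$ and of one factor $\Oc[w]/(w^2-h)$, where $h$ is an equation of the discriminant. After multiplying $w$ by a unit, we may take the same $h$ for both. An isomorphism of the quadratic factors preserves the trace, so it is $w\mapsto\pm w$. Exactly one sign induces the identity of $E$.

These local isomorphisms are unique, so they glue outside the origin. The resulting isomorphism of free modules extends across the origin by Hartogs' theorem.
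\end{proof}

\section{Deformations of the discriminant and braid monodromy}
\label{sec-braid}

\begin{Notation}
Let $p$ be simple. Choose coordinates $(x,y)$ in which, up to a unit, $F$ is a Weierstrass polynomial in $y$. The semi-universal deformation $\Dc\to T$ of $\Delta$ is given by
$$F_t=F+t_1g_1+\dots+t_\tau g_\tau,$$
where $\tau=\tau(\Delta)$ is the Tjurina number and the $g_i$ are monomials of smaller degree in $y$ than $F$ (cf.~\cite{GLS}). Let $r_t(x)$ be the discriminant of $F_t$ with respect to $y$.

Fix a small disc $D$ on whose closure $r_0$ vanishes only at $0$, and a point $x_0\neq0$ of $D$. Take for $T$ a ball so small that the zeros of $r_t$ in $D$ stay in $|x|<|x_0|$. Put $W=D\times\C$ and $\Delta_t=\{F_t=0\}\subset W$. Base points are taken on a line $y=y_0$ with $|y_0|$ large.

The fundamental groups of $(\{x_0\}\times\C)\setminus\Delta_t$, for $t\in T$, are canonically identified with one free group $\Phi$. The monodromy of $p$ is a homomorphism $\rho:\Phi\to\mathfrak S_m$ sending meridians to transpositions.
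\end{Notation}

The fundamental group of $D\setminus\{r_t=0\}$ acts on $\Phi$ by braids. Let $\Gamma_t\subset\operatorname{Aut}\Phi$ be its image. By the Zariski--van Kampen theorem, $\pi_1(W\setminus\Delta_t)$ is the quotient of $\Phi$ by the relations $\beta(g)=g$, for $\beta\in\Gamma_t$ and $g\in\Phi$.

\begin{defi}
We denote by $\Sigma$ the set of $t\in T$ such that $\rho$ factors through $\pi_1(W\setminus\Delta_t)$, that is,
$$\Sigma=\{t\in T:\ \rho\circ\beta=\rho\ \text{ for all }\beta\in\Gamma_t\}.$$
For $t\in\Sigma$, the Grauert--Remmert extension theorem \cite{GR} gives a finite covering $p_t:S_t\to W$ with monodromy $\rho$ and with $S_t$ normal. Its discriminant is the reduced curve $\Delta_t$.
\end{defi}

The germ $(\Sigma,0)$ does not change when $D$ is shrunk.

\begin{lem}
The set $\Sigma$ is a closed analytic subset of $T$.
\end{lem}

\begin{proof}
A finite set of loops avoiding the zeros of $r_t$ also avoids those of $r_{t'}$ for $t'$ near $t$. Hence $\Gamma_t\subset\Gamma_{t'}$, and $\Sigma$ is closed.

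Let $T_j$ be the analytic set where $r_t$ has at most $j$ distinct zeros in $D$. On $T_j\setminus T_{j-1}$ the zeros move without colliding, so $\Gamma_t$ is locally constant. Thus $\Sigma$ is a union of closures of connected components of the sets $T_j\setminus T_{j-1}$. These closures are analytic and form a locally finite family.
\end{proof}

\begin{lem}
\label{lem-family}
Let $Y$ be a connected complex manifold and let $a:Y\to\Sigma$ be holomorphic. There is a finite covering $\Xc\to W\times Y$, with $\Xc$ normal, whose fibre at each $s\in Y$ coincides with $p_{a(s)}$ over $W\setminus\Sing\Delta_{a(s)}$. The direct image $\Ec$ of $\Oc_\Xc$ is reflexive, and it is locally free outside the singular points of the curves $\Delta_{a(s)}$.
\end{lem}

\begin{proof}
Let $M\subset D\times Y$ be the complement of the hypersurface $R=\{r_{a(s)}(x)=0\}$. The map $M\to Y$ is a fibration outside a proper analytic subset of $Y$. So $\pi_1(M)$ is generated by loops in a general fibre and loops in the section $x=x_0$. The former preserve $\rho$ by hypothesis. The latter act trivially on $\Phi$, because $T$ is a ball.

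The complement of $a^*\Dc$ in $M\times\C$ has fundamental group $\Phi\rtimes\pi_1(M)$, the splitting being given by $y=y_0$. We may therefore extend $\rho$ to this group, trivially on the second factor. The meridians of $R\times\C$ can be taken in $y=y_0$, so $\rho$ descends to $\pi_1((W\times Y)\setminus a^*\Dc)$.

Let $\Xc$ be the associated normal covering. Near a smooth point of a curve $\Delta_{a(s)}$, the divisor $a^*\Dc$ is smooth over $Y$, and $\Xc$ consists of a fold and of unramified sheets. The assertions follow.
\end{proof}

The fibres of $\Xc\to Y$ need not be normal, so $\Xc$ need not be a deformation of the surfaces $S_t$. The next two sections deal with this difficulty.

\section{A local Chern number}
\label{sec-gamma}

Let $q:V\to U$ be a finite flat covering of a smooth complex surface, with reduced discriminant $\Delta_q$. We do not assume $V$ connected. Outside $\Delta_q$, differentiation along the sheets gives a flat connection $\nabla$ on the vector bundle $q_*\Oc_V$.

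Along the smooth part of $\Delta_q$, let $\iota$ exchange the two sheets of the fold and fix the others. Then $P=\frac12(1-\iota^*)$ is a horizontal projector of rank one. If the fold is $w^2=u$, the image of $P$ is spanned by $w$, and $\nabla-\frac{du}{2u}P$ is a holomorphic connection.

Call a $C^\infty$ connection on $q_*\Oc_V$, defined away from $\Sing\Delta_q$, {\em adapted} if outside $\Delta_q$ it has the form $\nabla+\theta P$. Here $\theta$ is a scalar $1$-form, supported in a neighbourhood of $\Delta_q$ on which $P$ is defined. Adapted connections exist, by a partition of unity.

The curvature of an adapted connection is $d\theta\cdot P$. Since $P$ has rank one, {\em its second Chern form vanishes identically}. The same computation applies in families of coverings. It also applies to the linear interpolation between two adapted connections, regarded as a connection over the product with $[0,1]$.

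\begin{defi}
\label{def-gamma}
Let $z\in U$ and let $\B$ be a small closed ball around $z$. Choose a $C^\infty$ connection $\nabla'$ on $q_*\Oc_V$ over $\B$ which is adapted near $\partial\B$, and put
$$\gamma(q,z)=\int_\B c_2(\nabla').$$
For $t\in\Sigma$ we put $\gamma(t)=\sum_{z\in\Sing\Delta_t}\gamma(p_t,z)$.
\end{defi}

By the vanishing above and Stokes' formula, $\gamma(q,z)$ is independent of $\nabla'$ and $\B$. It is zero if $z\notin\Sing\Delta_q$, and it does not change when unramified sheets are added. The same integral over a larger ball gives the sum of the $\gamma(q,z)$ for $z$ in that ball.

\begin{lem}
\label{lem-gamma}
{\rm(i)} If $U$ is compact, then $\sum_z\gamma(q,z)=c_2(q_*\Oc_V)$.

\noindent{\rm(ii)} Two folds on distinct pairs of sheets, over the two branches of a node, give $\gamma=1/4$. The covering $w^3+xw+y=0$, over a cusp, gives $\gamma=1/3$.

\noindent{\rm(iii)} Consider a finite flat covering of a neighbourhood of $\B\times Y$, where $Y$ is a connected manifold. Assume that the discriminants of the fibres are reduced and have no singular point on $\partial\B$. Then the sum of the numbers $\gamma$ over $\B\times\{s\}$ does not depend on $s\in Y$.
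\end{lem}

\begin{proof}
Assertion (i) is the Chern--Weil formula.

For (ii), first take the disjoint union of the double coverings of $\p^2$ branched along two transverse smooth conics. The bundle is $\Oc^2\oplus\Oc(-1)^2$, so $c_2=1$, and there are four nodes. Next project a smooth cubic surface from a general point of $\p^3$. The bundle is $\Oc\oplus\Oc(-1)\oplus\Oc(-2)$, so $c_2=2$, and the singularities of the discriminant are six cusps.

For (iii), take a path $I$ in $Y$ and a connection over $\B\times I$ which is adapted near $\partial\B\times I$. Then apply Stokes' formula to its second Chern form.
\end{proof}

\section{The defect of flatness along an arc}
\label{sec-defect}

Let $a:(\C,0)\to(\Sigma,0)$ be a holomorphic arc with parameter $s$, and let $\Xc$ and $\Ec$ be as in lemma~\ref{lem-family}. A reflexive sheaf on a manifold is locally free outside a set of codimension three. After shrinking the arc, $\Ec$ is therefore locally free outside the origin of $\C^3$, where it has depth at least two.

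For $s\neq0$ the restriction $\Ec_s$ is the direct image of $\Oc_{S_{a(s)}}$, since both sheaves are locally free and they agree outside a finite set. The restriction $\Ec_0=\Ec/s\Ec$ is torsion-free and agrees with $E$ outside the origin, so $\Ec_0\subset E$. Put
$$\delta(a)=\dim_\C E/\Ec_0.$$

\begin{prop}
\label{prop-defect}
{\rm(i)} The deformation $a^*\Dc$ lifts if and only if $\delta(a)=0$.

\noindent{\rm(ii)} For small $s\neq0$, one has $\gamma(a(s))=\gamma(0)+\delta(a)$.

\noindent{\rm(iii)} One has $\delta(a)\leq p_g(S,0)$, the geometric genus of $(S,0)$.
\end{prop}

\begin{proof}
(i) If $\delta(a)=0$, then $\Ec_0=E$ is free. So $\Ec$ is free, and it is a deformation of $p$ with discriminant $a^*\Dc$. Conversely, the total space of a lifting is Cohen--Macaulay and smooth in codimension one, hence normal. It has monodromy $\rho$, so it is $\Xc$, and $\Ec_0=E$.

(ii) Near the origin of $\C^3$ choose a resolution
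$$0\to\Oc^{l}\to\Oc^{l+m}\to\Ec\to0.$$
Take a small ball $\B\subset\C^2$, then $s$ so small that the singular points of the curves stay in the interior of $\B$ along the segment $I=[0,s]$.

Consider the four-sphere $\mathbb S=\partial(\B\times I)$. Orient it so that the top $\B\times\{s\}$ has its complex orientation; the bottom $\B\times\{0\}$ then has the opposite one. Let $E^\sharp$ be the vector bundle on $\mathbb S$ which equals $\Ec$ outside the origin and equals $E$ on the bottom. Using a connection which is adapted near $\partial\B\times I$, we get
$$\int_{\mathbb S}c_2(E^\sharp)=\gamma(a(s))-\gamma(0).$$

On the other hand, the resolution gives a complex of vector bundles
$$0\to\C^l\to\C^{l+m}\to E^\sharp\to0$$
on $\mathbb S$, exact outside the origin. Since $s$ is not a zero divisor on $\Ec$, its restriction to the bottom is a holomorphic free resolution of $E/\Ec_0$. Its class in $K(\B,\partial\B)$ is thus $\delta(a)$ times the class of the Koszul complex of a point (cf.~\cite{AH}). The latter has $\operatorname{ch}_2=1$, that is $c_2=-1$, for the complex orientation. The first two bundles of the complex are trivial and the bottom is negatively oriented. Hence $\int_{\mathbb S}c_2(E^\sharp)=\delta(a)$.

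(iii) Write $\Ext^i(-)$ for $\Ext^i(-,\omega_{\C^3})$ at the origin. We have
$$\Ext^0(\Ec)=\omega_\Xc,\qquad \Ext^1(\Ec_0)=\Ext^1(E)=\omega_S,$$
and $\Ext^2(\Ec_0)\cong\Ext^3(E/\Ec_0)$ has length $\delta(a)$. Multiplication by $s$ on $\Ec$ gives an exact sequence
$$\omega_\Xc\xrightarrow{\ \mathrm{res}\ }\omega_S\to\Ext^1(\Ec)\xrightarrow{\ s\ }\Ext^1(\Ec)\to\Ext^2(\Ec_0)\to0,$$
where $\mathrm{res}(\eta)$ is the residue of $\eta/s$. The module $\Ext^1(\Ec)$ has finite length, so the kernel and cokernel of $s$ on it have the same length. Hence the cokernel of $\mathrm{res}$ has length $\delta(a)$.

Let $\pi:\widetilde\Xc\to\Xc$ be a resolution in which the strict transform $\widetilde S$ of the special fibre is smooth. Then $\widetilde S$ is a resolution of $S$. By Grauert--Riemenschneider vanishing \cite{Ta}, $R^1\pi_*\omega_{\widetilde\Xc}=0$. So the residue map $\pi_*\omega_{\widetilde\Xc}(\widetilde S)\to\pi_*\omega_{\widetilde S}$ is onto. A section of $\pi_*\omega_{\widetilde\Xc}(\widetilde S)$ has the form $\eta/s$ with $\eta\in\pi_*\omega_{\widetilde\Xc}\subset\omega_\Xc$. The image of $\mathrm{res}$ therefore contains $\pi_*\omega_{\widetilde S}$, which has colength $p_g(S,0)$ in $\omega_S$.
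\end{proof}

\section{Description of the semi-universal deformation using the discriminant}
\label{sec-main}

Let $B_S$ be the base of the semi-universal deformation of $(S,0)$ \cite{Gr}, with its possibly non-reduced structure. Writing $\Theta$ for germs of vector fields, put
$$M_p=\Oc_{S,0}^2\big/\big(dp(\Theta_{S,0})+\{\eta\circ p:\eta\in\Theta_{\C^2,0}\}\big),\qquad k=\dim_\C M_p.$$

\begin{thm}
\label{main}
Let $(S,0)$ be a normal surface singularity and let $p$ be a simple projection, for instance a generic one. Then $k$ is finite, and there is a closed complex subgerm $B$ of $(T,0)$ with the following properties.

\noindent{\rm(i)} For any germ $(Z,0)$ and any morphism $a:(Z,0)\to(T,0)$, the deformation $a^*\Dc$ of $\Delta$ lifts if and only if $a$ factors through $B$.

\noindent{\rm(ii)} There is an isomorphism $B\cong B_S\times(\C^k,0)$. Under it, $\Dc|_B$ lifts to the pull-back of the semi-universal deformation of $(S,0)$.

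\noindent{\rm(iii)} As a germ of set, $B=\{t\in\Sigma:\gamma(t)=\gamma(0)\}$. The deformed surface at $t\in B$ is $S_t$.

\noindent{\rm(iv)} If $(S,0)$ is rational, then $B=\Sigma$ as a germ of set.
\end{thm}

Before the proof, here is an example where the numerical condition is needed.

\begin{Example}
\label{ex-cubic}
Let $C\subset\p^2$ be a smooth cubic. The incidence surface $\{(u,\ell):u\in C\cap\ell\}$ is a triple covering of the dual plane. It is branched along the dual sextic $G(x,y,s)=0$, which has nine cusps. Over a general line $s=0$ it restricts to the projection of $C$ from a point.

Let $(S,0)$ be the cone over $C$, with the corresponding projection. Then $\Delta=\{G(x,y,0)=0\}$ consists of six lines. Smoothing $S$ to an affine cubic surface produces six cusps, so $\gamma(0)=2$. The monodromy also extends over the deformation $G(x,y,s)$ of $\Delta$, but there $\gamma=3$. Along this arc $\delta=1=p_g$. So $B\neq\Sigma$, and the bound of prop.~\ref{prop-defect}~(iii) is attained.
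\end{Example}

We prove theorem~\ref{main} in three steps.

\medskip
\noindent{\bf A) Construction of $B$ --} Let $T^1_p$ be the vector space of first-order deformations of $p$ up to equivalence. The two components of $p$ extend to any deformation of $S$, so there is an exact sequence
$$0\to M_p\to T^1_p\to T^1_S\to0.$$

Taking discriminants gives a linear map $T^1_p\to T^1_\Delta$, which is injective. Indeed, a trivial deformation of $\Delta$ becomes constant after an automorphism of the ambient space, and lemma~\ref{lem-unique} then shows that the deformation of $p$ is trivial. In particular $k$ is finite.

Choose $\xi_1,\dots,\xi_k\in\Oc_{S,0}^2$ giving a basis of $M_p$. Extend $p$ and the $\xi_i$ to the total space of the semi-universal deformation of $S$. Then $\mathfrak p=p+\sum c_i\xi_i$ is a deformation of $p$ over $B_S\times(\C^k,0)$, and its Kodaira--Spencer map is an isomorphism onto $T^1_p$.

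The discriminant of $\mathfrak p$ is induced by a morphism $B_S\times(\C^k,0)\to T$. This morphism is injective on Zariski tangent spaces, so it is a closed embedding. Call its image $B$. An isomorphism of deformations of a plane curve germ extends to the ambient space. So, after replacing $\mathfrak p$ by an equivalent deformation, its discriminant is exactly $\Dc|_B$. This gives (ii) and the ``if'' part of (i).

\medskip
\noindent{\bf B) The universal property --} We first check that $\mathfrak p$ is formally versal. Let $Z_1\subset Z$ be a small extension of Artinian germs, with ideal $\C\varepsilon$. Let $\mathfrak q$ be a deformation of $p$ over $Z$ whose restriction to $Z_1$ is equivalent to $\varphi_1^*\mathfrak p$, for some $\varphi_1:Z_1\to B$.

The automorphism of $\C^2\times Z_1$ involved in this equivalence lifts to $Z$, so we may assume that it is the identity. By the versality of $B_S$, we can extend $\varphi_1$ to $\varphi:Z\to B$ in such a way that the isomorphism of the underlying deformations of $S$ extends too. Then $\mathfrak q$ and $\varphi^*\mathfrak p$ differ by $\varepsilon\xi$, with $\xi\in\Oc_{S,0}^2$. Write
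$$\xi=\sum c_i\xi_i+dp(v)+\eta\circ p.$$
The first term is absorbed by changing the $\C^k$-component of $\varphi$. The other two are absorbed by automorphisms of the source and the target. Thus $\varphi_1$ extends to a morphism inducing $\mathfrak q$.

Now let $a:Z\to T$ be such that $a^*\Dc$ lifts. We must show that $a$ factors through $B$. By Krull's intersection theorem we may assume $Z$ Artinian. By induction on the length, we may assume that $Z$ is a small extension of some $Z_1$ which $a$ maps to $B$.

Choose $j$ with $\mathfrak m_Z^{j+1}=0$, and let $B_j\subset B$ be defined by $\mathfrak m_B^{j+1}$. Define $Z^+$ by
$$\Oc_{Z^+}=\Oc_{B_j}\times_{\Oc_{Z_1}}\Oc_Z.$$
It is a small extension of $B_j$, and $\mathfrak m_{Z^+}^{j+1}=0$. The inclusion of $B_j$ and the morphism $a$ define $a^+:Z^+\to T$. By lemma~\ref{lem-unique}, the liftings over $B_j$ and over $Z$ agree over $Z_1$. They glue to a lifting $\mathfrak q$ of $(a^+)^*\Dc$.

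By formal versality, the inclusion $B_j\subset B$ extends to a morphism $\varphi:Z^+\to B$ inducing $\mathfrak q$. It factors through $B_j$, so it is a retraction, and $\Oc_{Z^+}=\Oc_{B_j}\oplus\C\varepsilon$. The morphisms $a^+$ and $\varphi$ to $T$ agree on $B_j$. They therefore differ by $\varepsilon v$, for a tangent vector $v$ of $T$ at $0$.

Restrict to the subspace $\operatorname{Spec}\C[\varepsilon]=\varphi^{-1}(0)$ of $Z^+$. There $\mathfrak q$ is trivial, hence so is its discriminant, whose class in $T^1_\Delta$ is $v$. So $v=0$ and $a^+=\varphi$. In particular $a$ factors through $B$, which proves (i).

\medskip
\noindent{\bf C) The points of $B$ --} For $t\in B$ near $0$, the fibre of $\mathfrak p$ is a finite flat covering with reduced discriminant $\Delta_t$ and with monodromy $\rho$ on $\Phi$. Hence $t\in\Sigma$, and this fibre, being normal, is $S_t$.

Let $Y$ be an irreducible analytic subgerm of $(\Sigma,0)$ of positive dimension. Apply lemma~\ref{lem-family} to a resolution $\widetilde Y\to Y$ of an irreducible representative. The locus where $\Ec$ is not locally free has codimension at least three in $W\times\widetilde Y$. It is finite over $\widetilde Y$, since it consists of singular points of the curves. So its image in $\widetilde Y$ is a proper analytic subset. By lemma~\ref{lem-gamma}~(iii), $\gamma$ has a constant value $\gamma_Y$ outside a proper analytic subset $Y_1$ of $Y$.

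By (i) and prop.~\ref{prop-defect}, an arc in $(Y,0)$ which is not contained in $Y_1$ lies in $B$ if and only if $\gamma_Y=\gamma(0)$. Such arcs exist, and if $Y\not\subset B$ they can be chosen not contained in $B$. We obtain:

\begin{Conclusion}
\label{conc}
One has $Y\subset B$ if and only if $\gamma_Y=\gamma(0)$. In all cases, $0\leq\gamma_Y-\gamma(0)\leq p_g(S,0)$.
\end{Conclusion}

Thus the conditions $t\in B$ and $\gamma(t)=\gamma(0)$ are equivalent on $Y$ outside a proper analytic subgerm. This subgerm is $Y_1$ if $Y\subset B$, and $Y_1\cup(Y\cap B)$ otherwise. By induction on the dimension, the two conditions are equivalent on all of $(\Sigma,0)$. This is (iii).

If $(S,0)$ is rational, then $p_g=0$, and conclusion~\ref{conc} shows that every component of $\Sigma$ lies in $B$. This is (iv).\qed

\section{Smoothing components}
\label{sec-smoothing}

\begin{defi}
\label{def-ordinary}
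A finite covering of an open subset of $\C^n$ is {\em ordinary over a point} if, in suitable coordinates $u_1,\dots,u_n$ centred at that point, it is the disjoint union of unramified sheets and of at most one of the following:

(a) a fold $w^2=u_1$;

(b) two folds $w^2=u_1$ and $w^2=u_2$;

(c) a cusp $w^3+u_1w+u_2=0$.

\noindent A point $t\in\Sigma$ is {\em ordinary} if $p_t$ is ordinary over every point of $W$.
\end{defi}

In terms of the discriminant data, $t\in\Sigma$ is ordinary when $\Delta_t$ has only nodes and cusps and, at each of them, $\rho$ takes different values on the two standard local meridians. If there are $\nu$ nodes and $\kappa$ cusps, lemma~\ref{lem-gamma} gives
$$12\gamma(t)=3\nu+4\kappa.$$

We shall use the openness of versality: for small $t$, the family $\Dc\to T$ is a versal deformation of the multi-germ formed by all the singular points of $\Delta_t$ (cf.~\cite{GLS}).

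\begin{lem}
\label{lem-stratum}
Near an ordinary point, $\Sigma$ is the manifold of codimension $\nu+2\kappa$ in $T$ along which all the nodes and cusps persist.
\end{lem}

\begin{proof}
By the openness of versality, this locus is a manifold of the stated codimension. The family is topologically trivial along it, so it lies in $\Sigma$. A non-trivial member of the semi-universal deformation of a node or a cusp has an equation $v^2=h(u)$ in which $h$ has a simple root. The two local meridians then become equal, and $\rho$ does not extend.
\end{proof}

Choose a small representative of $\Sigma$ whose irreducible components are those of the germ. Call a component {\em ordinary} if it contains an ordinary point. The condition of having exactly $\nu$ nodes and $\kappa$ cusps is constructible, and by the lemma it holds on an open subset of such a component. It thus holds outside a proper analytic subset. On the connected complement the family is equisingular, so all its points are ordinary.

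\begin{thm}
\label{thm-smoothing}
Under the isomorphism $B\cong B_S\times\C^k$, the smoothing components of $(S,0)$ correspond bijectively to the ordinary components of $\Sigma$ on which
$$3\nu+4\kappa=12\gamma(0).$$
If $(S,0)$ is rational, this equality holds on every ordinary component. The smoothing component has dimension $\tau(\Delta)-k-\nu-2\kappa$, and its Milnor fibre has Euler characteristic $\mu(\Delta)+m-1-2\nu-3\kappa$.
\end{thm}

\begin{proof}
An ordinary component of $\Sigma$ satisfying the equality lies in $B$ by theorem~\ref{main}. So it is a component of $B$, and its general fibre is smooth.

Conversely, let $t$ be a general point of a component $C$ of $B$, and suppose that $S_t$ is smooth. Over each singular point of $\Delta_t$, perturb the multi-germ of $p_t$, keeping its source fixed, into a stable map. A stable map of surfaces is ordinary. The discriminants of these perturbations form a deformation of the multi-germ of $\Delta_t$. By the openness of versality, it is induced from $(T,t)$, and we obtain points $t'$ arbitrarily close to $t$.

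Outside small balls around the singular points, the family of curves is topologically trivial. So the perturbed coverings glue with the old one, and $t'$ is an ordinary point of $\Sigma$. By lemma~\ref{lem-gamma}~(iii), $\gamma(t')=\gamma(t)=\gamma(0)$. Hence $t'\in B$, and so $t'\in C$. By lemma~\ref{lem-stratum}, the sets $B$ and $\Sigma$ coincide near $t'$. Thus $C$ is an ordinary component of $\Sigma$, of dimension $\tau(\Delta)-\nu-2\kappa$.

The rational case follows from theorem~\ref{main}~(iv). Finally $\chi(\Delta_t)=1-\mu(\Delta)+\nu+2\kappa$, and counting the points in the fibres of $p_t$ gives $\chi(S_t)=m-\chi(\Delta_t)-\nu-\kappa$.
\end{proof}

\begin{Example}
For the cone over the rational normal quartic, $\Delta$ consists of six lines. Here $\tau=\mu=25$, $k=6$ and $\gamma(0)=3$. The branch curves of the quartic scroll and of the Veronese surface have $(\nu,\kappa)=(4,6)$ and $(0,9)$. Both satisfy $3\nu+4\kappa=36$. We find Pinkham's two components \cite{Pi}, of dimensions $3$ and $1$, with Milnor fibres of Euler characteristic $2$ and $1$.

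In general, eliminating $\nu$ and $\kappa$ shows that the dimension minus twice the Euler characteristic is the same for all smoothing components. This agrees with Wahl's formula \cite{Wa2}.
\end{Example}

\section{The discriminant in dimension at least three}
\label{sec-torelli}

A plane curve does not determine the surface above it: six lines are the discriminant of coverings of degree $2$, $3$ and $4$. We now show that this ambiguity almost disappears in higher dimension.

\begin{defi}
Let $(X,0)$ be a normal germ of dimension $n\geq3$. A finite map $p:(X,0)\to(\C^n,0)$ is {\em ordinary} if it is ordinary over every point outside an analytic subset of codimension at least three. Its discriminant is its reduced branch hypersurface.
\end{defi}

If $X$ is smooth in codimension two, a generic linear projection is ordinary. Indeed, by Mather's theorem \cite{Ma}, its multi-jets on the smooth part of $X$ are transverse to the contact classes. The multi-germs which then occur in codimension at most two are those of def.~\ref{def-ordinary}.

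\begin{thm}
\label{thm-torelli}
Let $p_i:(X_i,0)\to(\C^n,0)$, for $i=1,2$ and $n\geq3$, be ordinary maps of degrees $m_1\leq m_2$ with the same discriminant $\Delta$. Assume one of the following:

\noindent{\rm(i)} $(m_1,m_2)$ is neither $(3,4)$ nor $(4,4)$;

\noindent{\rm(ii)} the smooth parts of small representatives of $X_1$ and $X_2$ have $H^1(-,\F)=0$.

\noindent Then $(X_1,0)$ and $(X_2,0)$ are isomorphic over $(\C^n,0)$.
\end{thm}

Both exceptions in (i) occur. The sextic with nine cusps of example~\ref{ex-cubic} is the branch curve of a triple covering and of inequivalent quadruple coverings \cite{Ca}, and one takes the cones over them.

Let $U$ be a small ball around $0$. Let $N\subset U$ be an analytic subset of codimension at least three outside which both maps are ordinary. Put
$$\Omega=U\setminus N,\qquad V_i=p_i^{-1}(\Omega),\qquad \Pi=V_1\times_\Omega V_2.$$
The $V_i$ are connected manifolds. All cohomology below has coefficients in $\F$.

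\begin{lem}
\label{lem-hartogs}
Let $\alpha\in H^1(\Pi)$. After shrinking $U$, one can write $\alpha=\mathrm{pr}_1^*\alpha_1+\mathrm{pr}_2^*\alpha_2$ with $\alpha_i\in H^1(V_i)$.
\end{lem}

\begin{proof}
We use three standard facts on the perverse $t$-structure for constructible complexes with coefficients in a field (cf.~\cite[chap.~5]{Di}).

(a) The subcategory ${}^pD^{\geq0}$ is preserved by finite direct images, by $Rj_*$ for the inclusion $j$ of a Zariski open set, and by external tensor products.

(b) If $i$ is the inclusion of the zero set of one function, then $i^*[-1]$ preserves ${}^pD^{\geq0}$. This follows from the $t$-exactness of nearby and vanishing cycles.

(c) If $L\in{}^pD^{\geq0}$ and $N$ is a closed analytic set, then $R\Gamma_NL$ is concentrated in degrees $\geq-\dim N$.

Let $j:\Omega\to U$ be the inclusion and put $K_i=Rj_*(p_i|_{V_i})_*\F$. Since $V_i$ is smooth, (a) gives $(K_1\boxtimes K_2)[2n]\in{}^pD^{\geq0}(U\times U)$. The diagonal is defined by $n$ equations, so (b) gives $(K_1\otimes K_2)[n]\in{}^pD^{\geq0}(U)$. By (c), $R\Gamma_N(K_1\otimes K_2)$ lies in degrees $\geq n-\dim N\geq3$. Therefore
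$$H^1(U,K_1\otimes K_2)\cong H^1(\Omega,K_1\otimes K_2)=H^1(\Pi).$$

Regard $\alpha$ as a class on $U$ and take its germ at $0$. Since $(X_i,0)$ is irreducible, $\mathcal H^0(K_i)_0=\F$. The K\"unneth formula for stalks gives
$$\mathcal H^1(K_1\otimes K_2)_0=\mathcal H^1(K_1)_0\oplus\mathcal H^1(K_2)_0,$$
which is the assertion.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm-torelli}]
Let $G=\pi_1(U\setminus\Delta)$, and let $\rho_i$ be its action on a general fibre $I_i$ of $p_i$. This action is transitive and its image is generated by transpositions, so $\rho_i$ maps onto $\mathfrak S_{m_i}$. It suffices to prove that $\ker\rho_1=\ker\rho_2$. For then $m_1=m_2$, and $\rho_1,\rho_2$ differ by an automorphism of the symmetric group which preserves the class of transpositions. Such an automorphism is inner, and a normal covering is determined by its monodromy.

Suppose first that $\Delta$ has no cuspidal edge. Then it has normal crossings outside $N$, and $G$ is abelian by the theorem of L\^e and Saito \cite{LS}. So $m_i\leq2$, and the result is clear. From now on, $\Delta$ has a cuspidal edge passing through $0$.

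\smallskip
\noindent{\bf A) A double covering of $\Pi$ --} At each of its points, $\Pi$ has one or two local branches, all smooth. Indeed, the product with an unramified sheet is smooth, and so is the product of two folds over transverse branches of $\Delta$. Two folds over the same branch give $w^2=w'^2$. Over a point of the cuspidal edge, the two cusps are isomorphic coverings, since the braid group on three strands has only one surjection onto $\mathfrak S_3$ up to conjugacy. Their product is
\begin{equation}
\label{eq-cusp}
(w-w')(w^2+ww'+w'^2+u_1)=0.
\end{equation}

Consider the locally constant $\F$-valued functions on the normalisation of $\Pi$ which take {\em different} values on the two branches, at every point where there are two. Locally on $\Pi$ such functions exist, and any two differ by a constant. They therefore form an $\F$-torsor $A$ on $\Pi$. Over the complement of $\Delta$, this torsor is canonically trivial.

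By lemma~\ref{lem-hartogs}, after shrinking $U$, the torsor $A$ is the sum of the pull-backs of two torsors $\widetilde V_i\to V_i$. Let $\widetilde I_i\to I_i$ be their restrictions to the general fibres. The canonical trivialisation of $A$ gives a $G$-invariant function
$$c:\widetilde I_1\times\widetilde I_2\to\F.$$
It changes by $1$ when either argument is replaced by the other point above the same sheet.

\smallskip
\noindent{\bf B) An invariant pairing --} Let $H_i\subset\F^{I_i}$ be the space of vectors whose coordinates sum to zero. Choose a point $\tilde a$ above each sheet $a$, and put
$$\langle v,v'\rangle=\sum_{a\in I_1,\ b\in I_2}v_a\,v'_b\;c(\tilde a,\tilde b),\qquad v\in H_1,\ v'\in H_2.$$
Changing $\tilde a$ adds $v_a\sum_bv'_b=0$, and similarly for $\tilde b$. So this pairing does not depend on the choices, and it is $G$-invariant.

Place the base point near the cuspidal edge. Number the three sheets of each cusp by the roots of $w^3+u_1w+u_2$. Choose the points above them from local sections of $\widetilde V_1$ and $\widetilde V_2$. Then $c$ is a local section of $A$, so it takes one value on each branch of (\ref{eq-cusp}), and the two values differ. On these sheets, $c(\tilde a,\tilde b)$ is thus Kronecker's $\delta_{ab}$ plus a constant. In the bases $(e_1+e_2,\,e_2+e_3)$ of the corresponding planes of $H_1$ and $H_2$, the pairing has the invertible matrix
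$$\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$

\smallskip
\noindent{\bf C) Comparison of the monodromies --} Let $\overline H_i$ be the quotient of $H_i$ by the kernel of the pairing. The $G$-modules $\overline H_1$ and $\overline H_2$ are dual, so $G$ acts on both with the same kernel. The quotient $\overline G$ of $G$ by this kernel is a quotient both of $\mathfrak S_{m_1}$ and of $\mathfrak S_{m_2}$. By step B), the local monodromy group $\mathfrak S_3$ of the cusp acts faithfully on $\overline H_1$. So $\overline G$ is not abelian.

The only proper non-abelian quotient of a symmetric group is $\mathfrak S_4\to\mathfrak S_3$. If it occurs here, then $\overline G\cong\mathfrak S_3$ and $(m_1,m_2)$ is $(3,4)$ or $(4,4)$. Under hypothesis (i), therefore, $\ker\rho_1=\ker(G\to\overline G)=\ker\rho_2$.

Under hypothesis (ii), the torsors $\widetilde V_i$ are trivial. Then $c$ gives a $G$-invariant function on $I_1\times I_2$, which is not constant by step B). So $G$ is not transitive on $I_1\times I_2$. The complex permutation characters are $1+\chi_i$, where $\chi_i$ is irreducible, non-trivial and faithful on $\mathfrak S_{m_i}$. Intransitivity forces $\chi_1=\chi_2$ as characters of $G$, and again the kernels agree.
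\end{proof}

\begin{cor}
\label{cor-torelli}
Let $(X_1,0)$ and $(X_2,0)$ be normal germs of dimension $n\geq3$, smooth in codimension two, and let $\Delta_1,\Delta_2$ be the discriminants of generic projections. Assume that the multiplicities are not $3$ and $4$, and not both $4$; or else that both germs are isolated complete intersection singularities.

\noindent{\rm(i)} If $\Delta_1$ and $\Delta_2$ are isomorphic germs, then so are $X_1$ and $X_2$.

\noindent{\rm(ii)} If $\Delta_1$ and $\Delta_2$ have the same embedded topological type, then $X_1$ and $X_2$ are homeomorphic germs with the same multiplicity.
\end{cor}

\begin{proof}
The degree of a generic projection is the multiplicity. The link of an isolated complete intersection singularity of dimension at least three is simply connected \cite{Ha}. An isomorphism of hypersurface germs extends to $(\C^n,0)$. So (i) follows from the theorem.

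For (ii), pull back the covering $X_2$ by the ambient homeomorphism. This gives a normal covering $X_2'$, homeomorphic to $X_2$ and branched along $\Delta_1$. Smooth points, nodes and cusps are distinguished by the local fundamental groups of the complement. Moreover, a stratum of complex codimension at most two cannot be carried into an analytic set of codimension three. So $X_2'$ is ordinary over some point of each such stratum of $\Delta_1$, and hence all along it. The theorem now applies to $X_1$ and $X_2'$.
\end{proof}

We return to surfaces.

\begin{cor}
\label{cor-surface}
Let $p_i:(S_i,0)\to(\C^2,0)$, for $i=1,2$, be simple projections with the same discriminant, one of them of degree at least five. If a smoothing component of $S_1$ and a smoothing component of $S_2$ define the same subgerm of $T$, then $S_1$ and $S_2$ are isomorphic over $(\C^2,0)$.
\end{cor}

\begin{proof}
By theorem~\ref{thm-smoothing}, this subgerm contains an arc whose points other than $0$ are ordinary for both projections. The two coverings of $(\C^3,0)$ given by lemma~\ref{lem-family} have the same discriminant, and they are ordinary outside the origin. They are isomorphic by theorem~\ref{thm-torelli}, and so are their special fibres.
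\end{proof}

Rational surface singularities are smoothable \cite{Ar}. So a rational singularity of multiplicity at least five is determined by the subset $\Sigma$ of the semi-universal base of its discriminant.

\section{Scott deformations}
\label{sec-scott}

We finally answer the second question of \cite[rem.~11.6]{Bo}. Let $\sigma:\widetilde{\C^2}\to\C^2$ be the blow-up of the origin, with exceptional curve $L$, and let $\Delta'$ be the strict transform of $\Delta$. At each point of $\Delta'\cap L$ take coordinates $(u,v)$ with $L=\{v=0\}$, and replace the local equation $f(u,v)$ of $\Delta'$ by $f(u,v-s)$.

In a neighbourhood of $L$ this gives a curve $\Delta'_s$ with the same singularities as $\Delta'$. For small $s\neq0$ it meets $L$ transversally. The curves $\sigma(\Delta'_s)$ form the {\em Scott deformation} of $\Delta$.

\begin{cor}
Let $(S,0)$ be a minimal singularity of multiplicity $m$ and let $p$ be a generic projection. Then the Scott deformation of $\Delta$ lifts. The singularities of the deformed surface are those of the blow-up $S_1$ of $(S,0)$, together with one cone over the rational normal curve of degree $m$.
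\end{cor}

\begin{proof}
We use three facts recalled in \cite[\S10]{Bo}. The normalised pull-back of $p$ by $\sigma$ is $S_1\to\widetilde{\C^2}$. The inverse image under $p$ of a general line through $0$ has $m$ branches. The curve $\Delta$ has multiplicity $2m-2$.

By the second fact the monodromy around $L$ is trivial, so $S_1\to\widetilde{\C^2}$ is unramified outside $\Delta'$. Translate this covering together with $\Delta'$ near each point of $\Delta'\cap L$, and keep it fixed elsewhere. The pieces glue, because they are unramified over the overlaps. We get a flat family of coverings $S_{1,s}$ of a neighbourhood of $L$, branched along $\Delta'_s$. Restricting to the complement of $L$ shows that $\rho$ extends over the Scott deformation. Since $(S,0)$ is rational, that deformation lifts by theorem~\ref{main}.

The deformed surface is obtained from $S_{1,s}$ by contracting the inverse image $C_s$ of $L$. For $s\neq0$ the curve $C_s$ is smooth and avoids the singular points of $S_{1,s}$, which are those of $S_1$. It is connected, being a flat deformation of the reduced connected curve $C_0$. It covers $L$ with degree $m$ and with $2m-2$ simple branch points. So it is rational, and $C_s^2=-m$. Its contraction is the cone over the rational normal curve of degree $m$.
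\end{proof}

A deformation with these singularities was first constructed by de Jong and van Straten \cite{JS2}. Here it is obtained from the plane curve, as Bondil proposed.

\begin{rem}
Theorem~\ref{main} describes the points of $B$ by topological and numerical conditions. The non-reduced structure of $B$ is characterised only by the universal property (i). It would be interesting to have equations for it in terms of $\Delta$ and $\rho$.
\end{rem}

\end{document}
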